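\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Oh{\mathcal{O}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\SL{\operatorname{SL}}
\def\Sym{\operatorname{Sym}}
\def\tr{\operatorname{tr}}
\def\len{\operatorname{length}}
\def\ch{\operatorname{ch}}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{cor}[lemma]{Corollary}

\title{On irregular primes of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma\backslash\mathbb{H}^3$ be a closed hyperbolic $3$-manifold with imaginary quadratic trace field, whose complex length spectrum differs from that of its mirror image. It is shown that there are infinitely many primes $\p$ of degree one for which the pro-$p$ completion of the congruence subgroup $\Gamma(\p)$ is not $p$-adic analytic. This analogue of Jensen's theorem on irregular primes applies to the rational homology spheres of Calegari and Dunfield. It follows from a result on arbitrary closed hyperbolic $3$-manifolds: the lengths of the $\p$-adic cohomology groups of the symmetric powers of the holonomy determine the complex length spectrum, even if finitely many $\p$ are left out.
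\end{abstract}

\section*{Introduction}
The fundamental group $\Gamma$ of a closed hyperbolic $3$-manifold has many subgroups of finite index which are not congruence subgroups. At a single prime it can nevertheless behave as if it had the congruence subgroup property. For almost every prime $\p$ of degree one of the trace field, $\Gamma$ is dense in $\SL_2(\Z_p)$, and the pro-$p$ completion $P_\p$ of the congruence subgroup $\Gamma(\p)$ comes with a surjection
\[
P_\p\longrightarrow\ker\bigl(\SL_2(\Z_p)\to\SL_2(\F_p)\bigr).
\]
Either this is an isomorphism, or $P_\p$ is not $p$-adic analytic at all. We call $\p$ {\em regular} in the first case and {\em irregular} in the second. As for Kummer's regular primes, the first problem is to decide whether each case occurs infinitely often. If the first Betti number is positive, all these primes are irregular, so the problem concerns rational homology spheres. We know of no rational homology sphere for which either half of it had been decided.

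The study of these pro-$p$ groups goes back to Lubotzky \cite{Lu}, who applied the Golod--Shafarevich inequality to them. Boston and Ellenberg \cite{BE} used an analytic pro-$3$ completion to prove that the manifolds constructed by Calegari and Dunfield \cite{CD} are rational homology spheres. Numerical data on analytic completions are given in \cite[6.7]{CD}, and Calegari and Emerton \cite{CE} describe the growth of mod $p$ homology in the corresponding towers. For a related notion of regularity, in the stable homology of $\SL_N$, see \cite{Ca}. On the classical side, Jensen \cite{Je} proved that there are infinitely many irregular primes, using the growth of the Bernoulli numbers. Here the part of the Bernoulli numbers is played by the torsion in the cohomology of $\Gamma$ with coefficients in symmetric powers. Its growth was determined by Marshall and M\"uller \cite{MM} for arithmetic groups over imaginary quadratic fields. But growth alone says nothing about primes of degree one. At almost every inert prime the pro-$p$ completion fails to be analytic, and these primes might account for all of the torsion.

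Our main result (theorem \ref{jensen}) is that {\em a closed hyperbolic $3$-manifold with imaginary quadratic trace field has infinitely many irregular primes, provided that its complex length spectrum is not invariant under complex conjugation}. This includes the manifolds of Calegari and Dunfield. It is deduced from theorem \ref{compare}, which holds for all trace fields: two closed hyperbolic $3$-manifolds with different complex length spectra are distinguished by their twisted cohomology at infinitely many primes. When a manifold is compared with its mirror image, the inert primes and the regular primes drop out.

The closest earlier results on the second statement are those of M\"uller \cite{Mu} and of Menal-Ferrer and Porti \cite{MP}. They recover the volume, and the complex length spectrum up to conjugation, from the absolute values of the Reidemeister torsions of the symmetric powers. We only assume that these torsions are known up to $S$-units. The proof combines Park's complex valued form \cite{Pa} of the formula of Fried \cite{Fr} and M\"uller \cite{Mu} with a lower bound for linear forms in logarithms. The use of such bounds to produce new prime factors is familiar from the theory of recurrence sequences, see \cite{ST}.

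We do not obtain irregular primes for other trace fields, or for manifolds with a symmetric length spectrum. The infinitude of the regular primes remains open, as it does in the classical case.

\section{Regular primes and twisted cohomology}
This section relates regularity to the prime factors of certain algebraic numbers attached to the manifold. All hyperbolic $3$-manifolds are closed, connected and oriented.

\subsection{Congruence subgroups}\label{setup}
Let $M$ be a hyperbolic $3$-manifold. We fix a lift of its holonomy representation to $\SL_2(\C)$ and regard $\Gamma:=\pi_1(M)$ as a subgroup of $\SL_2(\C)$. The {\em trace field} $K\subset\C$, generated by the traces of the elements of $\Gamma$, is a number field which is not contained in $\R$. The $K$-span $A$ of $\Gamma$ is a quaternion algebra over $K$, and $\Gamma$ lies in its group of elements of reduced norm one (see \cite[Chapter 3]{MR}).

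For a prime $\p$ of $K$ we write $K_\p$, $\Oh_\p$, $v_\p$, $N\p$ and $p$ for the completion, its ring of integers, the normalized valuation, the norm and the residue characteristic. As $\Gamma$ is finitely generated, there is a finite set of primes $S$ such that for $\p\notin S$ we can fix an isomorphism $A\otimes_KK_\p\cong M_2(K_\p)$ which carries $\Gamma$ into $\SL_2(\Oh_\p)$. Let $\Gamma(\p)$ be the kernel of reduction modulo $\p$ on $\Gamma$, let $M(\p)$ be the corresponding cover of $M$, and let $P_\p$ be the pro-$p$ completion of $\Gamma(\p)$.

We include in $S$ the primes above $2$ and $3$. By strong approximation \cite{We} we may also assume that $\Gamma$ is dense in $\SL_2(\Z_p)$ for all $\p\notin S$ with $K_\p=\Q_p$. These primes will be called {\em good}. All but finitely many primes of degree one are good. For a good prime put
\[
G:=\SL_2(\Z_p),\qquad G_1:=\ker\bigl(G\to\SL_2(\F_p)\bigr).
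\]
Then $\Gamma(\p)=\Gamma\cap G_1$ is dense in the pro-$p$ group $G_1$, which gives a surjection $P_\p\to G_1$.

\subsection{Regular primes}
\begin{defn}
A good prime $\p$ is {\em regular} if $P_\p\to G_1$ is an isomorphism, and {\em irregular} otherwise.
\end{defn}

The next proposition is essentially contained in \cite{Lu}, \cite{BE} and \cite[section 6]{CD}. We include the short proof.

\begin{prop}\label{criterion}
For a good prime $\p$ the following are equivalent:
\begin{itemize}
\item[i)] $\p$ is regular.
\item[ii)] $P_\p$ is $p$-adic analytic.
\item[iii)] $H^1(M(\p),\F_p)$ has dimension $3$, and the triple cup product on it is not zero.
\end{itemize}
\end{prop}

\begin{proof}
Write $P:=P_\p$. We have $H^1(P,\F_p)=H^1(M(\p),\F_p)$, and $H^2(P,\F_p)$ injects into $H^2(M(\p),\F_p)$. By Poincar\'e duality a minimal presentation of $P$ therefore has $d$ generators and $r\leq d$ relations. The group $G_1$ is uniform of dimension $3$, so that $H^*(G_1,\F_p)$ is an exterior algebra on three generators of degree one \cite{La}. In particular $d\geq3$.

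Clearly i) implies ii). Assume iii). Then $H^i(G_1,\F_p)\to H^i(P,\F_p)$ is bijective for $i=1$ and injective for $i=2$. If $R$ is the kernel of $P\to G_1$, the five term exact sequence gives $H^1(R,\F_p)^{G_1}=0$. Hence $R=1$, and i) holds.

Finally assume that iii) fails. Suppose that the relations lie in the $k$-th Zassenhaus subgroup of the free pro-$p$ group, and that $1-dt+rt^k\leq0$ for some $0<t<1$. Then the Golod--Shafarevich inequality \cite[Chapter 7]{Ko} shows that the Hilbert series of the graded algebra of $\F_p[[P]]$ diverges at $t$. For an analytic group this algebra has polynomial growth \cite{La}, so $P$ is not analytic. If $d\geq4$, this applies with $k=2$ and $t=1/2$. If $d=3$ and the triple product is zero, then all cup products of classes of degree one vanish, by Poincar\'e duality. As $p$ is odd, we can then take $k=3$ \cite[(3.9.13)]{NSW}, and again $t=1/2$.
\end{proof}

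\noindent{\bf Remark:} If $K$ is imaginary quadratic, it is also the invariant trace field. Strong approximation then shows that $\Gamma(\p)$ maps onto $(\Z/p)^6$ for almost all inert $\p$. By the last part of the proof, $P_\p$ is not analytic for such $\p$. This is why only primes of degree one are considered.

\subsection{The torsion of the symmetric powers}\label{torsion}
In this subsection $K$ may be replaced by any larger number field in $\C$, and $S$ by the set of primes above it.

For $m\geq1$ the representation $\Sym^{2m}\C^2$ of $\Gamma$ has a model $V_m$ over $K$. Indeed, if $A_0\subset A$ is the space of elements of trace zero, one can take the quotient of $\Sym^mA_0$ by the multiples of the invariant element of $\Sym^2A_0$. The groups $H^i(M,V_m)$ vanish for all $i$. For $i=0$ this follows from the Zariski density of $\Gamma$, for $i=1$ it is a theorem of Raghunathan \cite{Ra}, and the other cases follow by Poincar\'e duality.

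Fix a finite cell decomposition of $M$, lifts of the cells to the universal cover, and a basis of $V_m$. The cochain complex $C^*(M,V_m)$ is then an acyclic complex of $K$-vector spaces with bases, and has a {\em Reidemeister torsion} (see \cite{Tu})
\[
\tau_m(M)\in K^\times.
\]
Up to sign it does not depend on the choices, because $\Gamma$ acts with determinant one and $M$ has Euler characteristic zero. We normalize the torsion so that multiplication by $a$ on $K$, as a complex in degrees $i-1$ and $i$, has torsion $a^{(-1)^i}$.

For $\p\notin S$ let $L_m:=\Sym^{2m}\Oh_\p^2$. This is a $\Gamma$-stable lattice in $V_m\otimes_KK_\p$, and its cohomology groups are finite. Put
\[
\chi_\p(M,m):=\sum_{i=0}^3(-1)^i\len_{\Oh_\p}H^i(M,L_m).
\]
We denote by $h$ the absolute logarithmic height of an algebraic number.

\begin{lemma}\label{height}
For $\p\notin S$ one has $v_\p(\tau_m(M))=\chi_\p(M,m)$. Moreover, $h(\tau_m(M))=O(m^2)$, with a constant depending on $M$.
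\end{lemma}

\begin{proof}
Compute the torsion over $K_\p$ with a basis of $L_m$. By the theory of elementary divisors, $C^*(M,L_m)$ is a direct sum of complexes $\Oh_\p\xrightarrow{a}\Oh_\p$ with $a\neq0$. Passing to bases adapted to this decomposition changes the torsion by a unit. For each summand the first formula is clear.

For the second statement we conjugate $\Gamma$ into $\SL_2(E)$ for a number field $E$, and use the monomial basis of $\Sym^{2m}E^2$. The boundary maps of the universal cover are fixed matrices over $\Z[\Gamma]$. Hence there are positive integers $b$ and $c$, independent of $m$, with the following property. The differentials of $C^*(M,\Sym^{2m}E^2)$ are matrices of size $O(m)$, and after multiplication by $b^m$ their entries are algebraic integers all of whose conjugates have absolute value at most $c^m$. So each minor of these matrices has height $O(m^2)$. The torsion is an alternating product of three such minors \cite[section 2]{Tu}.
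\end{proof}

\subsection{The torsion at a regular prime}
Let $\p$ be a good prime, and put $W_m:=L_m\otimes\Q_p/\Z_p$. This is a discrete $G$-module. As $\Gamma$ is dense in $G$, restriction from continuous cohomology gives an injection $H^1(G,W_m)\to H^1(\Gamma,W_m)$. We denote its cokernel by $X_\p(m)$. It is the part of the cohomology which does not come from congruence subgroups.

\begin{prop}\label{local}
There are integers $e(p,m)$, depending only on $p$ and $m$, such that
\[
\chi_\p(M,m)=e(p,m)+\len X_\p(m)
\]
for every good prime $\p$. If $\p$ is regular, then $X_\p(m)=0$ for all $m\geq1$.
\end{prop}

\begin{proof}
Since $V_m$ is acyclic, we have
\[
H^0(M,L_m)=0,\quad H^1(M,L_m)=H^0(\Gamma,W_m),\quad H^2(M,L_m)=H^1(\Gamma,W_m).
\]
By Poincar\'e duality $H^3(M,L_m)$ is the module of coinvariants $(L_m)_\Gamma$. By density, the invariants and the coinvariants do not change if $\Gamma$ is replaced by $G$. This gives the formula with
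\[
e(p,m):=-\len H^0(G,W_m)+\len H^1(G,W_m)-\len\,(L_m)_G.
\]

Now let $\p$ be regular and let $z:\Gamma\to W_m$ be a cocycle. As $\Gamma$ is finitely generated, $z$ takes values in the finite module $W_m[p^n]$ for some $n$. It defines a homomorphism
\[
\phi:\Gamma\to W_m[p^n]\rtimes G,\qquad \gamma\mapsto(z(\gamma),\gamma).
\]
This maps $\Gamma(\p)$ into the pro-$p$ group $W_m[p^n]\rtimes G_1$. So its restriction to $\Gamma(\p)$ extends continuously to $P_\p=G_1$. Thus $\phi$ is continuous for the topology which $G$ induces on $\Gamma$, and it extends to $G$. Hence $z$ is the restriction of a continuous cocycle on $G$.
\end{proof}

\noindent{\bf Remark:} The same argument with coefficients $\F_p$ shows that $H^1(M,\F_p)=H^1(G,\F_p)=0$ if $\p$ is regular. So there are no regular primes unless $M$ is a rational homology sphere.

\section{The torsion and the length spectrum}
We now use the numbers $\tau_m(M)$ to construct elements of $K$ which are too close to $1$ to be composed of few primes.

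\subsection{The product formula}
Every $\gamma\neq1$ in $\Gamma$ has exactly one eigenvalue of absolute value less than $1$. Let $q_\gamma$ be its square. Then $(\tr\gamma)^2=q_\gamma+2+q_\gamma^{-1}$, and $-\log q_\gamma$ is the complex length of the closed geodesic of $\gamma$. For $0<|q|<1$ let
\[
\nu_M(q):=\#\{\text{conjugacy classes of primitive }\gamma\in\Gamma\text{ with }q_\gamma=q\}.
\]
We call the function $\nu_M$ the {\em complex length spectrum} of $M$. The series $\sum_q\nu_M(q)|q|^s$ converges for $s>2$. Hence the product
\[
F_m(M):=\prod_q\prod_{k>m}(1-q^k)^{\nu_M(q)}
\]
converges absolutely for $m\geq2$. The following consequence of a theorem of Park is derived in the appendix.

\begin{prop}\label{park}
There are a sign $\epsilon$, independent of $M$, and a polynomial $f_M\in\C[T]$ of degree at most $2$ such that for all $m\geq2$
\[
\tau_m(M)^{12\epsilon}=\exp(f_M(m))\,F_m(M)^{12}.
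\]
\end{prop}

Now let $M$ and $M'$ be two hyperbolic $3$-manifolds, and let $K\subset\C$ be a number field which contains both trace fields. We remove the polynomials by taking third differences. For $m\geq2$ put
\begin{equation}\label{defu}
u_m:=\prod_{j=0}^3\left(\frac{\tau_{m+j}(M)}{\tau_{m+j}(M')}\right)^{12\epsilon(-1)^j\binom3j}\in K^\times.
\end{equation}
By lemma \ref{height} we have $h(u_m)=O(m^2)$.

\begin{lemma}\label{close}
Suppose that $\nu_M\neq\nu_{M'}$. Then there are $\kappa>0$ and an integer $s\geq1$ such that among any $s$ consecutive sufficiently large integers there is an $m$ with
\[
0<|u_m-1|\leq e^{-\kappa m}.
\]
\end{lemma}

\begin{proof}
Expanding the logarithm and summing over $k$ gives
\[
F_m(M)=\exp\Bigl(-\sum_q\nu_M(q)\sum_{n\geq1}\frac{q^{n(m+1)}}{n(1-q^n)}\Bigr).
\]
Put $\nu:=\nu_M-\nu_{M'}$. By proposition \ref{park} we have $u_m=\exp(-12\lambda_m)$, where
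\[
\lambda_m:=\sum_q\nu(q)\sum_{n\geq1}\frac1n(1-q^n)^2q^{n(m+1)}.
\]
Only finitely many $q$ with $\nu(q)\neq0$ lie outside any neighbourhood of $0$. Let $\rho<1$ be the largest absolute value of such a $q$, and let $q_1,\dots,q_s$ be those of absolute value $\rho$. There is a $\rho_1<\rho$ such that $|q|^n\leq\rho_1$ for all terms of the double series, except for those with $n=1$ and $q=q_i$. As $\sum_q\sum_n|\nu(q)||q|^{3n}$ converges, it follows that
\[
\lambda_m=\sum_{i=1}^sa_iq_i^m+O(\rho_1^m),\qquad a_i:=\nu(q_i)(1-q_i)^2q_i\neq0.
\]
Consider the vector with entries $\sum_ia_i(q_i/\rho)^{m+j}$ for $0\leq j<s$. It is the image of $(a_i(q_i/\rho)^m)_i$ under a fixed invertible Vandermonde matrix. Its length is therefore bounded below by a positive constant, independently of $m$. So $\lambda_m\neq0$ for at least one of any $s$ consecutive large integers $m$. As $\lambda_m=O(\rho^m)$, the claim holds with any $\kappa$ such that $0<\kappa<-\log\rho$.
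\end{proof}

\subsection{Prime factors of numbers close to one}
We use the following form of Matveev's bound for linear forms in logarithms.

\begin{thm}[Matveev \cite{Ma}, see {\cite[Theorem 9.4]{BMS}}]\label{matveev}
For every number field $K\subset\C$ there is a constant $C_0$ with the following property. Let $n\geq1$, let $\alpha_1,\dots,\alpha_n\in K^\times$, and let $b_1,\dots,b_n$ be integers of absolute value at most $B$, where $B\geq3$. If $\alpha_1^{b_1}\cdots\alpha_n^{b_n}\neq1$, then
\[
-\log\bigl|\alpha_1^{b_1}\cdots\alpha_n^{b_n}-1\bigr|\leq C_0^n\,\log B\,\prod_{i=1}^n\max\{1,h(\alpha_i)\}.
\]
\end{thm}

Recall that for $u\in K^\times$ one has
\begin{equation}\label{valuations}
\sum_\p|v_\p(u)|\log N\p\leq2[K:\Q]\,h(u).
\end{equation}

\begin{cor}\label{sunit}
There is a constant $C\geq1$, depending only on $K$, such that the following holds. If $u\in K^\times$ is not a root of unity, and $v_\p(u)=0$ for all $\p$ outside $\{\p_1,\dots,\p_t\}$, then
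\[
-\log|u-1|\leq C^{t+1}\log(3+h(u))\prod_{i=1}^t\log(3N\p_i).
\]
\end{cor}

\begin{proof}
In this proof the implied constants depend only on $K$. Let $a$ be the class number of $K$, let $w$ be the number of its roots of unity, and let $\varepsilon_1,\dots,\varepsilon_r$ be fundamental units. By the unit theorem, $\p_i^a$ has a generator $\pi_i$ whose conjugates have comparable absolute values. Then $h(\pi_i)=O(\log N\p_i)$. By (\ref{valuations}) the unit $u^a\prod_i\pi_i^{-v_{\p_i}(u)}$ has height $O(h(u))$. Hence
\[
u^{aw}=\prod_{i=1}^t\pi_i^{wv_{\p_i}(u)}\prod_{j=1}^r\varepsilon_j^{b_j},
\]
where all exponents are $O(h(u))$. Since $u^{aw}\neq1$, theorem \ref{matveev} gives a bound of the required form for $-\log|u^{aw}-1|$. We may assume that $|u-1|\leq1$, and then $|u^{aw}-1|=O(|u-1|)$.
\end{proof}

\subsection{Comparison of two manifolds}
Let $M$, $M'$ and $K$ be as in (\ref{defu}). Denote by $D(M,M')$ the set of primes $\p$ of $K$ such that $v_\p(\tau_m(M))\neq v_\p(\tau_m(M'))$ for some $m\geq1$.

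\begin{thm}\label{compare}
If $\nu_M\neq\nu_{M'}$, then $D(M,M')$ is infinite, and there is a $c>0$ such that for large $x$ it contains at least $c\log\log\log x$ primes of norm at most $x$. In particular, if
\[
\chi_\p(M,m)=\chi_\p(M',m)
\]
for all $m\geq1$ and all $\p$ outside a fixed finite set, then $M$ and $M'$ have the same complex length spectrum.
\end{thm}

\begin{proof}
The constants $c_1,c_2,\dots$ below depend only on $M$, $M'$ and $K$. Order $D(M,M')$ by increasing norm. Let $t\geq0$, and suppose that the set has at least $t$ elements, the first $t$ being $\p_1,\dots,\p_t$. Put
\[
y_i:=\log\log(3N\p_i)>0,\qquad Y_t:=y_1+\dots+y_t,\qquad \Omega:=C^{t+1}e^{Y_t}\geq1,
\]
with $C$ as in corollary \ref{sunit}. Let $c_1$ be a large constant. By lemma \ref{close} there is an $m$ with
\[
c_1\Omega^2\leq m\leq c_1\Omega^2+s\qquad\text{and}\qquad 0<|u_m-1|\leq e^{-\kappa m}.
\]
As $K$ contains only finitely many roots of unity and $m\geq c_1$, the number $u_m$ is not one of them if $c_1$ is large.

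Suppose that $v_\p(u_m)=0$ for all $\p$ outside $\{\p_1,\dots,\p_t\}$. Corollary \ref{sunit} and the bound $h(u_m)\leq c_2m^2$ then give
\[
\kappa m\leq\Omega\log(3+c_2m^2)\leq\sqrt m\,\log(3+c_2m^2).
\]
This is false for all $m\geq c_1$ if $c_1$ is large enough, independently of $t$. So there is a prime $\p\notin\{\p_1,\dots,\p_t\}$ with $v_\p(u_m)\neq0$. By (\ref{defu}) it belongs to $D(M,M')$. Thus this set has at least $t+1$ elements, and by induction it is infinite.

By (\ref{valuations}) we also have
\[
\log N\p_{t+1}\leq\log N\p\leq2[K:\Q]c_2m^2\leq c_3\Omega^4.
\]
Taking logarithms gives $y_{t+1}\leq4Y_t+c_4(t+1)$, that is, $Y_{t+1}\leq5Y_t+c_4(t+1)$. Hence $\log\log(3N\p_t)\leq Y_t\leq c_55^t$ for all $t$, which gives the lower bound. The last statement follows from lemma \ref{height}.
\end{proof}

\subsection{The infinitude of irregular primes}
We return to a single manifold $M$, with trace field $K$. Its mirror image $\overline M$ is the same manifold with the opposite orientation. As its holonomy we take the complex conjugate of that of $M$. Then
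\begin{equation}\label{mirror}
\nu_{\overline M}(q)=\nu_M(\bar q),\qquad \tau_m(\overline M)=\pm\overline{\tau_m(M)}.
\end{equation}

\begin{thm}\label{jensen}
Let $M$ be a closed hyperbolic $3$-manifold whose trace field $K$ is imaginary quadratic. Suppose that $\nu_M(q)\neq\nu_M(\bar q)$ for some $q$. Then there are infinitely many primes $\p$ of $K$ of degree one such that $X_\p(m)\neq0$ for some $m\geq1$. These primes are irregular, so that the pro-$p$ completion of $\Gamma(\p)$ is not $p$-adic analytic. For some $c>0$ and all large $x$, at least $c\log\log\log x$ of them have norm at most $x$.
\end{thm}

\begin{proof}
Complex conjugation is the non-trivial automorphism of $K$. So $\overline M$ also has trace field $K$, and theorem \ref{compare} applies to the pair $M$, $\overline M$. Enlarge $S$ so that it is stable under conjugation, and let $\p\in D(M,\overline M)$ be a prime outside $S$. By (\ref{mirror}) there is an $m$ with
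\[
v_\p(\tau_m(M))\neq v_\p\bigl(\overline{\tau_m(M)}\bigr)=v_{\bar\p}(\tau_m(M)).
\]
In particular $\p\neq\bar\p$. Thus $p$ splits in $K$, and both $\p$ and $\bar\p$ are good. The term $e(p,m)$ in proposition \ref{local} is the same for these two primes. With lemma \ref{height} we obtain
\[
\len X_\p(m)\neq\len X_{\bar\p}(m).
\]
So one of these two modules is not zero. The corresponding prime is irregular by proposition \ref{local}, and its pro-$p$ completion is not analytic by proposition \ref{criterion}. It has the same norm as $\p$, and arises in this way from at most two elements of $D(M,\overline M)$. The result now follows from theorem \ref{compare}.
\end{proof}

\noindent{\bf Example:} Let $A$ be a quaternion division algebra over an imaginary quadratic field $K$, and let $\mathcal B\subset A$ be a maximal order. Choose a prime $\q$ of $K$ of odd norm with $\q\neq\bar\q$, and let $\mathfrak Q$ be the two-sided prime ideal of $\mathcal B$ above it. Let $\Gamma_n$ be the group of elements of $1+\mathfrak Q^n$ of reduced norm one. For large $n$ it is torsion free, and $M_n:=\Gamma_n\backslash\mathbb H^3$ is a closed hyperbolic $3$-manifold with trace field $K$.

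These manifolds satisfy the hypothesis of theorem \ref{jensen}. Indeed, for $\gamma\in\Gamma_n$ the reduced norm $2-\tr\gamma$ of $\gamma-1$ lies in $\q$. Suppose that the complex length spectrum were invariant under conjugation. Every $\gamma\neq1$ is a power of a primitive element, so the set of all $(\tr\gamma)^2$ would be invariant as well. Hence $(\tr\gamma)^2\equiv4\bmod\bar\q$ for all $\gamma\in\Gamma_n$. But by strong approximation $\Gamma_n$ is dense in the group of elements of norm one of $\mathcal B\otimes_{\Oh_K}\Oh_{\bar\q}$. This group contains a root of unity $\zeta$ of order $N\q+1\geq4$, coming from the unramified quadratic extension of $K_{\bar\q}$. Since $(\tr\zeta)^2-4=(\zeta-\zeta^{-1})^2$ is a unit, this is a contradiction.

Take in particular $K=\Q(\sqrt{-2})$, let $A$ be ramified exactly at the two primes above $3$, and let $\q$ be one of them. Then the $M_n$ are the manifolds of Calegari and Dunfield \cite{CD}. They are rational homology spheres by \cite{BE}, and by theorem \ref{jensen} each of them has infinitely many irregular primes.

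\appendix

\section{The eta invariants in Park's formula}
In this appendix we derive proposition \ref{park}. The lift of the holonomy determines a spin structure on $M$, with spinor bundle $\Sigma$. For $n\geq1$ let $\eta_n$ be the eta invariant of the Dirac operator of $M$ twisted by $\Sym^{2n-1}\Sigma$, with its Levi-Civita connection. Put
\[
\theta_n:=\eta_n-\eta_{n-1}-(6n^2-6n+1)\eta_1.
\]
Let $\mathbb V=\operatorname{Vol}(M)+2\pi^2i\operatorname{CS}(M)$ be the complex volume of $M$. The main theorem of Park \cite{Pa} states that for $n\geq3$ the Reidemeister torsion $\mathcal T_n$ of $M$ with coefficients in $\Sym^{2n-2}\C^2$ satisfies
\begin{equation}\label{parkformula}
\mathcal T_n^{-12}=\exp(6\pi i\theta_n)\,\exp\Bigl(\frac2\pi(6n^2-6n+1)\mathbb V\Bigr)\prod_{[\gamma]}\prod_{k\geq n}(1-q_\gamma^k)^{12}.
\end{equation}
Here $[\gamma]$ runs through the primitive conjugacy classes of $\Gamma$, so that the last factor is $F_{n-1}(M)^{12}$. We have $\mathcal T_n=\pm\tau_{n-1}(M)^{-\epsilon}$, where the sign $\epsilon$ accounts for the two conventions for the torsion of a complex. Only the shape of (\ref{parkformula}) is used, and conventions of sign and orientation play no role. It remains to see that $\theta_n$ is congruent modulo $\Z$ to a polynomial in $n$ of degree at most $2$.

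The spin manifold $M$ bounds a compact spin $4$-manifold $Y$. Give $Y$ a metric which is a product near the boundary. A half spinor bundle $E$ of $Y$ is an $\operatorname{SU}(2)$-bundle with connection which restricts to $\Sigma$ on $M$. By the index theorem of Atiyah, Patodi and Singer \cite{APS},
\[
\int_Y\hat A(Y)\ch(\Sym^{2n-1}E)-\frac{\eta_n+d_n}{2}
\]
is an integer, where $d_n$ is the dimension of the kernel of the twisted Dirac operator on $M$. On the level of Chern--Weil forms one has
\[
\ch(\Sym^{2n-1}E)=2n+\frac{n(4n^2-1)}{3}\ch_2(E).
\]
Hence there is a real polynomial $Q$ of degree at most $3$ with $\eta_n\equiv Q(n)\bmod\Z$ for all $n\geq1$. It follows that
\[
\theta_n\equiv Q(n)-Q(n-1)-(6n^2-6n+1)\eta_1\mod\Z,
\]
and the right hand side has degree at most $2$ in $n$. Substituting this into (\ref{parkformula}), with $n=m+1$, gives proposition \ref{park}.

\end{document}
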